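\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\et}{\textup{\'et}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Pos}{Pos}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GSpin}{GSpin}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
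\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[N\'eron--Ogg--Shafarevich criterion]{On the N\'eron--Ogg--Shafarevich criterion for irreducible symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Good reduction of irreducible symplectic varieties is expected to be governed by the second cohomology, at least away from small primes. We prove a criterion for potentially good reduction of irreducible symplectic varieties with $b_2\geq 5$ which carry a Lagrangian fibration of index prime to the residue characteristic $p$. It holds for every deformation type and every polarization degree, and for all $p$ outside a finite set depending only on the dimension. We deduce a birational criterion for varieties of large Picard number.
\end{abstract}

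\maketitle

\section{Introduction}

An abelian variety over a $p$-adic field has good reduction if and only if its $\ell$-adic Tate module is unramified. This is the criterion of N\'eron, Ogg and Shafarevich (\cite{ST}).

In this paper, we study the same question for irreducible symplectic varieties, with the second cohomology in place of the Tate module. For K3 surfaces with an ample line bundle $L$ such that $p>L^2+4$, Matsumoto \cite{Mat} proved that unramifiedness implies potentially good reduction, and this was refined by Liedtke and Matsumoto \cite{LM}. Bragg and Yang \cite{BY} treated all degrees prime to $p\geq5$ when the expected reduction is ordinary or supersingular, and reduced the other cases to the Hecke orbit conjecture. In higher dimension, Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV} proved the analogue over a complex disc. Their tools are not available in mixed characteristic, and spreading out from characteristic $0$ only reaches primes which are large compared with the degree of a polarization.

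Let $K$ be a finite extension of $\Q_p$, and $X$ an irreducible symplectic variety of dimension $2n$ over $K$. We say that $X$ has \emph{potentially good reduction} if, for some finite extension $K'/K$, the variety $X_{K'}$ is the generic fiber of a smooth proper algebraic space over $\oo_{K'}$. We say that $X$ has \emph{finite monodromy} if the inertia group acts on $H^2_{\et}(X_{\overline K},\Q_\ell)$ through a finite quotient for some $\ell\neq p$. Let $q$ be the Beauville--Bogomolov pairing. The \emph{index} of a primitive isotropic class $e\in\NS(X_{\overline K})$ is the positive generator $m(e)$ of the ideal $q(e,\NS(X_{\overline K}))\subset\Z$. The \emph{class} of a Lagrangian fibration $\pi\colon X_{\overline K}\to\PP^n$ is the primitive class $e$ on the ray spanned by $\pi^*\oo(1)$, and its index is $m(e)$. For an elliptic K3 surface, this is the multisection index.

\begin{theorem}[see Theorem \ref{main}]\label{intro1}
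For every $n\geq1$ there exists a positive integer $N(n)$ with the following property. Let $p\nmid N(n)$, and let $X$ be a $2n$-dimensional irreducible symplectic variety with $b_2\geq5$ over a finite extension $K$ of $\Q_p$. Suppose that $X_{\overline K}$ has a Lagrangian fibration of index prime to $p$. Then $X$ has potentially good reduction if and only if $X$ has finite monodromy.
\end{theorem}

The point is that $N(n)$ does not depend on a polarization. The varieties in Theorem \ref{intro1} do not form a bounded family, as one sees already from the K3 surfaces with N\'eron--Severi lattice $U(m)$. We assume nothing about the deformation type, the singular fibers, the ramification of $K$ or the height of the reduction. The case $n=1$ is close to the results of \cite{BY}. For $n\geq2$, we know of no earlier criterion in mixed characteristic which covers all deformation types and unbounded degrees. Algebraic spaces cannot be avoided in general (\cite{Mat}), and a ramified extension of $K$ may be needed even when $H^2$ is unramified (\cite[Proposition 6.1]{Tak}).

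When the Picard number is large, a suitable fibration exists on a birational model. Good reduction up to birational equivalence is the notion used for the Shafarevich conjecture in \cite{Tak} and \cite{FLTZ}.

\begin{theorem}[see Section \ref{seclarge}]\label{intro2}
Let $p\nmid N(n)$, and let $X$ be a $2n$-dimensional irreducible symplectic variety of geometric Picard number $\rho$ over a finite extension $K$ of $\Q_p$. Suppose that one of the following holds.
\begin{itemize}
\item $\rho\geq5$, and $p$ does not divide the discriminant of $\NS(X_{\overline K})$.
\item $2\rho\geq b_2+3$.
\end{itemize}
Then $X$ has finite monodromy if and only if, after a finite extension of $K$, it is birational to an irreducible symplectic variety with good reduction. If $\rho=b_2-2$ and $b_2\geq7$, then such a birational model always exists.
\end{theorem}

The last assertion is a higher-dimensional version of the potentially good reduction of singular K3 surfaces (\cite{Mat2}). The condition $b_2\geq7$ holds for all known deformation types.

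\begin{remark}
We do not settle the criterion for all irreducible symplectic varieties: our method says nothing when there is no isotropic divisor class of index prime to $p$. The integer $N(n)$ is not explicit. To treat arbitrary deformation types, we use the recent preprints \cite{EM}, \cite{EFGMS}, \cite{OAsyz} and \cite{OAbase}, and only through Theorem \ref{syz}.
\end{remark}

We explain the idea of the proof. A Lagrangian fibration can be cut into pieces over the base and reglued by translations. These Tate--Shafarevich twists were studied by Markman \cite{Mar14}, Abasheva and Rogov \cite{AR}, \cite{Aba}, and are used in \cite{EFGMS} to reduce unbounded families to bounded ones. We construct one family of finite type of which every $X$ is a twist, and spread out only this family. The Kuga--Satake construction then shows that an $X$ with finite monodromy is a twist of a variety with a smooth projective model $\cX$. It remains to twist $\cX$ itself by a Brauer class of arbitrary order prime to $p$. For K3 surfaces, good reduction was transported along Brauer classes in \cite{BY} by means of moduli of twisted sheaves; see also \cite{HM} for the relation between twists and twisted line bundles.

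For a general deformation type there is no such moduli interpretation, and two problems arise. The first is that translations are defined only on the smooth fibers. We extend them to $\cX$ by an argument of Matsusaka--Mumford type (\cite{MM}), which works for translations by line bundles that are numerically trivial on \emph{all} fibers. The second is that the reduction of $\cX$ usually has more vertical curves than the generic fiber, and the twisting class need not vanish on them. We correct this by approximating an $\ell$-adic class by a section of the sheaf of relative numerical classes.

The paper is organized as follows. In Section \ref{sectwist}, we collect facts on Lagrangian fibrations over $\C$. In Section \ref{secfamily}, we construct the bounded family and spread it out. In Section \ref{secdvr}, we construct twists over a discrete valuation ring. In Section \ref{secmain}, we prove Theorem \ref{intro1}, and in Section \ref{seclarge} we deduce Theorem \ref{intro2}.

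\section{Lagrangian fibrations and their twists}\label{sectwist}

In this section we work over $\C$. Irreducible symplectic manifolds are assumed to be compact and K\"ahler. We write $q(x)=q(x,x)$.

\begin{theorem}\label{syz}
\begin{enumerate}
\item In each dimension, there are finitely many deformation types of irreducible symplectic manifolds with $b_2\geq5$.
\item A primitive nef isotropic class on a projective irreducible symplectic manifold of dimension $2n$ is the class of a Lagrangian fibration over $\PP^n$.
\end{enumerate}
\end{theorem}

\begin{proof}
The assertion (1) is \cite[Corollary 1.3]{EM}, which rests on \cite{EFGMS}. In (2), the fibration exists by \cite[Theorem 1.2]{EM} or \cite{OAsyz}, and its base is $\PP^n$ by \cite{OAbase}.
\end{proof}

We fix a connected component $\fM$ of the moduli space of marked irreducible symplectic manifolds with lattice $\Lambda$ of rank at least $5$. For $Z\in\fM$, we identify $H^2(Z,\Z)$ with $\Lambda$. Let $\Mon\subset\mathrm{O}(\Lambda)$ be the stabilizer of $\fM$. A \emph{period} is a vector $\sigma\in\Lambda_\C$, up to scalars, with $q(\sigma)=0$ and $q(\sigma,\overline\sigma)>0$. The component $\fM$ singles out one of the two cones of positive real vectors orthogonal to $\sigma$. We denote it by $\Pos_\sigma$; it varies continuously with $\sigma$. We use the Torelli theorem in the following form.

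\begin{theorem}\label{torelli}
The group $\Mon$ has finite index in $\mathrm{O}(\Lambda)$. There exist a constant $C$ and a $\Mon$-invariant subset $\Phi=-\Phi\subset\Lambda$, with $-C\leq q(\delta)<0$ for all $\delta\in\Phi$, which satisfy the following. For every period $\sigma$, taking K\"ahler cones gives a bijection from the members of $\fM$ with period $\sigma$ to the connected components of
\[
\Pos_\sigma\setminus\bigcup_{\delta\in\Phi\cap\sigma^\perp}\delta^\perp .
\]
Members of $\fM$ with the same period are bimeromorphic.
\end{theorem}

\begin{proof}
For the first assertion, see \cite{Ver} and \cite[Theorem 8.2]{BL}. We take for $\Phi$ the set of primitive MBM classes. Their squares are bounded by \cite{AV20}. The remaining assertions follow from \cite{Huy}, \cite{Ver} and \cite[Theorem 5.16]{Mar11}, together with the deformation invariance of MBM classes and the description of the K\"ahler chambers in \cite{AV15}.
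\end{proof}

\begin{definition}
Let $e\in\Lambda$ be primitive and isotropic. For a period $\sigma$ orthogonal to $e$, we put $\Phi_\sigma:=\Phi\cap e^\perp\cap\sigma^\perp$. This set depends only on $\sigma$ modulo $\C e$. If $Z\in\fM$ has period $\sigma$ and $e$ is nef on $Z$, we put
\[
\Delta(Z):=\{\delta\in\Phi_\sigma\mid \delta\text{ is positive on the K\"ahler cone of }Z\}.
\]
Thus $\Phi_\sigma$ is the disjoint union of $\Delta(Z)$ and $-\Delta(Z)$. We call $(e,\Delta(Z))$ the \emph{type} of $(Z,e)$.
\end{definition}

The lattice $(\Lambda\cap e^\perp\cap\sigma^\perp)/\Z e$ is negative definite, so $\Phi_\sigma$ is finite modulo $\Z e$. Hence the hyperplanes $\delta^\perp$, for $\delta\in\Phi_\sigma$, are locally finite in the half space $\{x\in\Lambda_\R\mid q(x,e)>0\}$.

\begin{lemma}\label{nef}
Let $\sigma$ be a period such that $e$ lies in the closure of $\Pos_\sigma$. Let $\eta\in\Lambda\cap\sigma^\perp$ satisfy $q(\eta,e)>0$ and $q(\eta,\delta)\neq0$ for all $\delta\in\Phi_\sigma$. Then there exists $Z\in\fM$ with period $\sigma$ on which $\eta+je$ is ample for all large $j$. In particular, $Z$ is projective, $e$ is nef on $Z$, and $\Delta(Z)=\{\delta\in\Phi_\sigma\mid q(\eta,\delta)>0\}$.
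\end{lemma}

\begin{proof}
Take $\delta\in\Phi\cap\sigma^\perp$ with $q(\delta,e)>0$, and write $\delta=a\eta+be+\delta'$ with $\delta'$ orthogonal to $\eta$ and $e$. Then $a\geq1/q(\eta,e)$ and $q(\delta')\leq0$. From $q(\delta)\geq-C$ we get $2ab\,q(\eta,e)\geq-C-a^2q(\eta)$, and therefore
\[
q(\delta,\eta+je)\geq a\Bigl(j\,q(\eta,e)+\frac{q(\eta)}2-\frac{C}{2a^2}\Bigr).
\]
This is positive once $j$ exceeds a bound independent of $\delta$. For $\delta\in\Phi_\sigma$, the number $q(\delta,\eta+je)$ is nonzero and independent of $j$. So the classes $\eta+je$ with $j$ large lie in a single chamber of $\Pos_\sigma$, and Theorem \ref{torelli} gives $Z$.
\end{proof}

Now let $Z\in\fM$ be projective with period $\sigma$. Let $H$ be an ample line bundle on $Z$, and $\pi\colon Z\to B=\PP^n$ a Lagrangian fibration with class $e$. A class $s\in H^1(B,\pi_*T_{Z/B})$ is represented by a cocycle $(\xi_{\alpha\beta})$ of vertical vector fields. Regluing $Z$ by the automorphisms $\exp(\xi_{\alpha\beta})$, we obtain the \emph{twist} $Z^s\to B$.

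\begin{theorem}\label{twist}
\begin{enumerate}
\item We have $R^i\pi_*\oo_Z\simeq\Omega^i_B$, and contraction with $c_1(H)$ gives an isomorphism $\theta\colon\pi_*T_{Z/B}\to R^1\pi_*\oo_Z$.
\item The twists $Z^s$ form a family of irreducible symplectic (in particular K\"ahler) manifolds over $H^1(B,\pi_*T_{Z/B})\simeq\C$. With the marking given by parallel transport, the period of $Z^s$ is $\sigma+\lambda(s)e$ for a nonzero linear form $\lambda$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), see \cite{Mts} and \cite[Section 2.1]{Aba}. By \cite{AR} and \cite[Section 2.2]{Aba}, the family in (2) is the degenerate twistor family, whose periods are as stated. Its members are K\"ahler by \cite{SV} or \cite[Section 1.2]{Aba}.
\end{proof}

By (1), the Leray spectral sequence identifies $H^1(B,R^1\pi_*\oo_Z)$ with $H^2(Z,\oo_Z)$. We fix the sign of $\theta$ so that, on a smooth fiber $F$, it is the differential of the polarization
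\[
\varphi_H\colon\Aut^0(F)\to\mathrm{Pic}^0(F)=H^1(F,\oo_F)/H^1(F,\Z),\qquad g\mapsto g^*H\otimes H^{-1}.
\]

\begin{lemma}\label{period}
If $v\in H^2(Z,\Q)$ and $\theta(s)=v^{0,2}$, then $\lambda(s)=\pm q(\sigma,v)/q(e,H)$.
\end{lemma}

\begin{proof}
The Kodaira--Spencer class of $z\mapsto Z^{zs}$ at $z=0$ is the image of $s$ in $H^1(Z,T_Z)$. Contraction with this class sends $\sigma$ to $\pm\lambda(s)e$ and $c_1(H)$ to $\pm v^{0,2}$. It is skew with respect to $q$, since $q$ is flat in the family. Hence $\lambda(s)q(e,H)=\pm q(\sigma,v^{0,2})=\pm q(\sigma,v)$.
\end{proof}

\begin{lemma}\label{istwist}
Let $X\in\fM$ have period $\sigma+\lambda(s)e$. If $e$ is nef on $X$ and $\Delta(X)=\Delta(Z)$, then $X\simeq Z^s$.
\end{lemma}

\begin{proof}
A class $\delta\in\Phi_\sigma$ is of type $(1,1)$ on every twist, and it never vanishes on a K\"ahler class. Since K\"ahler classes can locally be chosen continuously, we have $\Delta(Z^s)=\Delta(Z)=\Delta(X)$. The class $e$ is nef on both $X$ and $Z^s$. So a class $\delta\in\Phi$ of type $(1,1)$ on $X$ with $q(\delta,e)\neq0$ has the sign of $q(\delta,e)$ on both K\"ahler cones. Thus the two cones coincide, and we conclude by Theorem \ref{torelli}.
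\end{proof}

\section{A bounded family of Lagrangian fibrations}\label{secfamily}

For a type $(e,\Delta)$, let $R\subset\Lambda$ be the primitive sublattice spanned over $\Q$ by $e$ and $\Delta$. Then $R/\Z e$ is negative definite, and $\Phi\cap R=\Delta\cup-\Delta$.

\begin{lemma}\label{types}
There are finitely many types modulo $\Mon$.
\end{lemma}

\begin{proof}
The group $\Mon$ has finitely many orbits of primitive isotropic vectors, so we may fix $e$. The stabilizer of $e$ maps onto a subgroup of finite index in $\mathrm{O}(e^\perp/\Z e)$. The lattice $R/\Z e$ is spanned over $\Q$ by vectors of bounded square, so its discriminant is bounded. Hence there are finitely many orbits of $R$, and we may fix $R$.

The set $\Delta$ is determined by a chamber of the locally finite hyperplane arrangement which $\Phi\cap R$ defines in the affine space $\{\kappa\in\Hom(R,\R)\mid\kappa(e)=1\}$. For $w$ in a subgroup of finite index of $e^\perp$, the isometry
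\[
x\mapsto x+q(x,e)w-q(x,w)e-\tfrac12q(w)q(x,e)e
\]
belongs to $\Mon$. These isometries preserve $e$ and $R$, and act on the affine space as a cocompact group of translations. So there are finitely many orbits of chambers.
\end{proof}

We fix a type $(e,\Delta)$ and put $V:=R^\perp/\Z e$. This is a lattice of signature $(2,r)$ with $r\geq0$. A period $\sigma$ orthogonal to $R$ defines a point $[\sigma]$ of the period domain of $V$. The points for which $e$ lies in the closure of $\Pos_\sigma$ form a connected component $D$ of this domain.

Let $\Mon_R\subset\Mon$ be the pointwise stabilizer of $R$. Its image in $\mathrm{O}(V)$ has finite index, because the pointwise stabilizer of $R$ in the algebraic group $\mathrm{O}(\Lambda_\Q)$ surjects onto $\mathrm{O}(V_\Q)$. We take a sufficiently small neat arithmetic subgroup of $\mathrm{Spin}(V_\Q)$ whose image $\Gamma\subset\mathrm{SO}(V)$ is contained in the image of $\Mon_R$, and put $S:=\Gamma\backslash D$. This is a smooth quasi-projective variety. The Kuga--Satake construction (\cite{Del72}) gives a finite morphism
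\[
S\to\mathcal{A}
\]
to a moduli scheme of polarized abelian varieties with level $3$ structure.

\begin{proposition}\label{family}
There exist a smooth surjective morphism $T\to S$ of finite type, a smooth projective family $f\colon\cZ\to T$ of irreducible symplectic varieties, and a flat $T$-morphism $\pi\colon\cZ\to\PP^n_T$ with the following property. Let $t\in T(\C)$, and let $x\in D$ lie over the image of $t$ in $S$. Then $\cZ_t$ has a marking for which $\cZ_t\in\fM$, the morphism $\pi_t$ is a Lagrangian fibration with class $e$, the period $\sigma$ is orthogonal to $R$ with $[\sigma]=x$, and $\Delta(\cZ_t)\supset\Delta$.
\end{proposition}

\begin{proof}
Take $x\in D$. The set $\Phi_\sigma$ is the same for all lifts $\sigma$ of $x$. By local finiteness, we can choose $\eta\in\Lambda$ which is positive on $e$ and on $\Delta$, and is not orthogonal to any element of this set. Let $\sigma$ be the lift of $x$ which is orthogonal to $\eta$. By Lemma \ref{nef} and Theorem \ref{syz}, there is a projective $Z\in\fM$ with period $\sigma$ and $\Delta(Z)\supset\Delta$, which has a Lagrangian fibration $\pi\colon Z\to\PP^n$ with class $e$.

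The lattice $\Lambda':=R+\Z\eta$ contains an ample class, so it is spanned over $\Q$ by very ample line bundles $H_i$. We embed $Z$ in a product of projective spaces by $\pi$ and the complete linear systems $|H_i|$. We have $H^1(Z,H_i)=0$. We also have $H^1(Z,\pi^*\oo(1))=0$, by Theorem \ref{twist} (1) and $H^0(\PP^n,\Omega^1(1))=0$. Therefore the Hilbert scheme is smooth at $[Z]$ over the locus in the Kuranishi space where $\Lambda'$ stays of type $(1,1)$. By the local Torelli theorem and the isomorphism $\Lambda'^\perp_\Q\simeq V_\Q$, this locus is a neighborhood of $x$ in $D$.

Let $T_x$ be a small connected Zariski open neighborhood of $[Z]$ in the Hilbert scheme. It is smooth, and it parametrizes irreducible symplectic varieties with a Lagrangian fibration over $\PP^n$. Its monodromy fixes $\Lambda'$, so it lies in $\Mon_R$. After replacing $T_x$ by a finite \'etale cover, we obtain a period map $T_x\to S$, which is algebraic by \cite{Bor}. It is smooth at the base point, and after shrinking $T_x$ it is smooth everywhere.

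Parallel transport gives markings on the fibers over $T_x$. The classes in $\Delta$ remain positive on the K\"ahler cones, as in the proof of Lemma \ref{istwist}. Since $\Gamma$ lifts to $\Mon_R$, every point of $D$ over the image of $t\in T_x(\C)$ is realized by a marking of the required kind. Finally, the images of the $T_x$ form a Zariski open cover of $S$. We take for $T$ the disjoint union of finitely many $T_x$ whose images cover $S$.
\end{proof}

We fix an $f$-ample line bundle $H$ on $\cZ$. For a Lagrangian fibration $Z\to\PP^n$, we write $H^2(Z)_0\subset H^2(Z,\Z)$ for the group of classes whose restriction to every fiber is zero.

\begin{lemma}\label{uniform}
\begin{enumerate}
\item There exist a surjective \'etale morphism $B'\to\PP^n_T$ of finite type and finitely many line bundles $E_i$ on $\cZ\times_{\PP^n_T}B'$ such that, for every $b\in B'(\C)$ with image $t\in T(\C)$, the image of $H^2(\cZ_t,\Q)\to H^2(\cZ_b,\Q)$ lies in the span of the classes $c_1(E_i)$.
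\item There exists an integer $k\geq1$ such that the following holds for every $t\in T(\C)$, with $Z=\cZ_t$. The integer $k$ kills $\ker\varphi_H$ for every smooth fiber of $\pi_t$, it kills the torsion of $H^2(Z_b,\Z)$ for every fiber $Z_b$, and
\[
kH^2(Z,\Z)\subset H^2(Z)_0+\NS(Z).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $b\in\PP^n_T(\C)$ over $t$, and $v\in H^2(\cZ_t,\Z)$. We extend $v$ to nearby fibers of $f$, and restrict it to $\pi^{-1}(U)$ for a small Stein neighborhood $U$ of $b$. Its image in $H^2(\pi^{-1}(U),\oo)=H^0(U,R^2\pi_*\oo_\cZ)$ vanishes over the smooth locus of $\pi$, since the fibers are Lagrangian. The sheaf $R^2\pi_*\oo_\cZ$ is torsion-free by \cite{Kol}, because $\omega_\cZ$ is a pullback from $T$. Hence $v$ is the class of a holomorphic line bundle on $\pi^{-1}(U)$. By Grothendieck's existence theorem and Artin approximation (\cite[Theorem 3.5]{Art}), there is an algebraic line bundle over an \'etale neighborhood of $b$ with the same restriction to $\cZ_b$.

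Applying this to a basis of $H^2(\cZ_t,\Z)$, we obtain line bundles which satisfy the condition at $b$. The set where the condition holds is constructible, and it is open in the classical topology. So it is Zariski open, and finitely many such neighborhoods cover $\PP^n_T$.

(2) The first two conditions can be met by constructibility. By (1), the image of $H^2(Z,\Q)$ in the mixed Hodge structure $H^2(Z_b,\Q)$ is of type $(1,1)$. So the period of $Z$ lies in $H^2(Z)_0\otimes\C$, and $H^2(Z)_0^\perp\subset\NS(Z)$. As $e\in H^2(Z)_0$, the Hodge index theorem shows that the totally isotropic subgroup $H^2(Z)_0\cap H^2(Z)_0^\perp$ is contained in $\Z e$. It follows that
\[
H^2(Z)_0+H^2(Z)_0^\perp+\Z H
\]
has finite index in $H^2(Z,\Z)$. The groups $H^2(\cZ_t)_0$ are the stalks of the constructible sheaf $\ker(R^2f_*\Z\to g_*R^2\pi_*\Z)$, where $g\colon\PP^n_T\to T$ is the projection. Hence this index takes finitely many values.
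\end{proof}

Over the open subset $B^\circ\subset\PP^n_T$ where $\pi$ is smooth, $\cZ$ is a torsor under an abelian scheme $J$. By Lemma \ref{uniform} (2), there is a homomorphism $\varphi'\colon J^\vee\to J$ with $\varphi_H\circ\varphi'=k$.

\begin{lemma}\label{spread}
There exist a finitely generated subring $A\subset\C$ and models over $A$ of the objects above, denoted by the same letters, such that the following hold.
\begin{enumerate}
\item The morphism $S\to\mathcal{A}$ is finite, and $T\to S$ is smooth and surjective.
\item The morphism $f$ is smooth and projective, $H$ is $f$-ample, and $\pi$ is flat. The open set $B^\circ$ is dense in every fiber of $\PP^n_T\to T$. Over $B^\circ$, the scheme $\cZ$ is a torsor under the abelian scheme $J$, and $\varphi_H\circ\varphi'=k$.
\item The morphism $B'\to\PP^n_T$ is \'etale and surjective. For every geometric point $b$ of $B'$ with image $t$ in $T$, and every prime $\ell$ invertible at $b$, the image of $H^2_{\et}(\cZ_t,\Q_\ell(1))\to H^2_{\et}(\cZ_b,\Q_\ell(1))$ lies in the span of the classes $c_1(E_i)$.
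\end{enumerate}
\end{lemma}

\begin{proof}
Only the last assertion needs an argument, since it involves all $\ell$ at once. We use the uniform constructibility theorem of Katz and Laumon (\cite[Section 3]{KL}; see also \cite{Ill}). After inverting an integer in $A$, it gives a finite stratification of $B'$, independent of $\ell$, such that $R^2\pi_*\Q_\ell$ is lisse on each stratum with $\ell$ inverted. We may assume that the strata are irreducible and, after localizing $A$, that they dominate $\Spec A$. On a stratum, the assertion says that a morphism of lisse sheaves
\[
R^2f_*\Q_\ell(1)\to R^2\pi_*\Q_\ell(1)/\langle c_1(E_i)\rangle
\]
is zero. This can be checked at one point. Each stratum has a complex point over the inclusion $A\subset\C$, and there it follows from Lemma \ref{uniform} (1).
\end{proof}

\section{Twists over a discrete valuation ring}\label{secdvr}

We keep the notation of Lemma \ref{spread}. In this section, we fix an isomorphism $\C\simeq\overline\Q_p$. Let $O\subset\overline\Q_p$ be the ring of integers in the maximal unramified extension of a finite extension of $\Q_p$. We assume that $A\subset O$, and fix a point $t\in T(O)$ over $A$. We put
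\[
\cX:=\cZ_t,\qquad \cB:=\PP^n_O,\qquad Z:=\cX\otimes_O\C,
\]
and write $\pi\colon\cX\to\cB$ for the fibration. Since $\cB$ is normal, we have $\pi_*\oo_\cX=\oo_\cB$.

Let $\cP:=R^1\pi_*\mathbb{G}_m$, a sheaf on the small \'etale site of $\cB$. Let $\cP^\tau\subset\cP$ be the subsheaf of sections which are numerically trivial on every geometric fiber of $\pi$. Recall that a line bundle on a projective scheme over an algebraically closed field is numerically trivial if and only if some power of it is algebraically trivial, and that this is an open condition in families (\cite[Section 4]{Kle}).

A section $M$ of $\cP^\tau$ over $U\to\cB$ gives a section of $J^\vee$ over the preimage $U^\circ$ of $B^\circ$. We define $\tau(M)$ to be the translation by $k\varphi'(M)$, an automorphism of $\cX_{U^\circ}$. The same definition applies to holomorphic line bundles over open subsets of $\PP^n(\C)$.

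\begin{lemma}\label{analytic}
Let $U\subset\PP^n(\C)$ be open, and let $M$ be a holomorphic line bundle on $Z_U$ which is numerically trivial on every fiber. Then $\tau(M)$ extends to an automorphism of $Z_U$, and $\tau(M)^*H\simeq H\otimes M^{k^2}$ locally on $U$. If $M=\exp(2\pi iy)$ with $y\in H^1(Z_U,\oo)$, then $\tau(M)=\exp(k^2\theta^{-1}y)$.
\end{lemma}

\begin{proof}
The assertions are local on $U$. The class $c_1(M)$ is torsion on each fiber. By Lemma \ref{uniform} (2), we may therefore assume that $U$ is Stein and $M^k=\exp(2\pi iy')$ with $y'\in H^1(Z_U,\oo)$. Put $\xi:=k\theta^{-1}y'$. The differential of $\varphi'$ is $k\theta^{-1}$, so $\exp(\xi)$ agrees with $\tau(M)$ on the smooth fibers. This gives the extension and the last assertion.

The line bundles $\exp(z\xi)^*H\otimes H^{-1}$, for $z\in\C$, form a topologically trivial line bundle on $Z_U\times\C$. We can write it as $\exp(2\pi iy_z)$ with $y_0=0$. Over the smooth fibers we have $y_z=z\theta(\xi)$ by continuity in $z$. Since $R^1\pi_*\oo_Z$ is locally free, this holds over all of $U$. For $z=1$ we get $\tau(M)^*H\otimes H^{-1}\simeq M^{k^2}$.
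\end{proof}

\begin{lemma}\label{extension}
For every section $M$ of $\cP^\tau$ over $U$, the translation $\tau(M)$ extends to an automorphism of $\cX_U$ over $U$. Thus $\tau$ is a homomorphism from $\cP^\tau$ to the \'etale sheaf $\Aut(\cX/\cB)$.
\end{lemma}

\begin{proof}
An extension is unique, so we may assume that $U$ is affine and $M$ is a line bundle. Put $U':=U^\circ\cup U[1/p]$. Its complement has codimension at least $2$ in $U$. By Lemma \ref{analytic}, the birational maps $\tau(M^{\pm1})$ are regular after base change to $\C$. Hence $\tau(M)$ is an automorphism of $\cX_{U'}$.

The line bundle $\tau(M)^*H\otimes H^{-1}\otimes M^{-k^2}$ on $\cX_{U'}$ is a pullback from $U'$. Indeed, this holds over $U^\circ$ by the definition of $\tau$, and over $U[1/p]$ by Lemma \ref{analytic} and GAGA. Since $U$ is regular, line bundles on $U'$ extend to $U$. Therefore $\tau(M)^*H$ extends to a line bundle $H'$ on $\cX_U$ which is numerically equivalent to $H$ on every fiber. In particular, $H'$ is ample.

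The scheme $\cX_U$ is regular, and the complement of $\cX_{U'}$ has codimension at least $2$ because $\pi$ is flat. So $\tau(M)$ induces an isomorphism of graded $\oo(U)$-algebras
\[
\bigoplus_{j\geq0}H^0(\cX_U,H^j)\simeq\bigoplus_{j\geq0}H^0(\cX_U,H'^j).
\]
Taking $\mathrm{Proj}$, we obtain the extension.
\end{proof}

Since $O$ is strictly henselian, smooth and proper base change identifies $H^2_{\et}(\cX,\mu_d)$ with $H^2(Z,\Z/d\Z)$ for $d$ prime to $p$. In this way, we regard a class in $H^2(Z,\Z)$ as an element of $H^2_{\et}(\cX,\Z_\ell(1))$ for every $\ell\neq p$. A class in $H^2(Z)_0$ need not vanish on the fibers of $\pi$ in characteristic $p$. The next lemma deals with this.

\begin{lemma}\label{approx}
Let $v\in H^2(Z)_0$, and let $d\geq1$ be prime to $p$. There exist an integer $a\geq1$ prime to $p$, an \'etale cover $\{U_i\}$ of $\cB$, and line bundles $L_i$ on $\cX_{U_i}$ satisfying the following.
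\begin{enumerate}
\item We have $c_1(L_i)=av$ in $H^2_{\et}(\cX_{U_i},\mu_{ad})$.
\item The line bundle $L_i\otimes L_j^{-1}$ is numerically trivial on every fiber over $U_i\times_\cB U_j$.
\item The line bundle $L_i$ is numerically trivial on every fiber over $U_i[1/p]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\cN:=\cP/\cP^\tau$, and let $\ell$ be a prime dividing $d$. For a geometric point $b$ of $\cB$, the stalk $\cN_b$ embeds in $\NS(\cX_b)$ modulo torsion. By the Kummer sequence, the map
\[
c_1\colon\cN_b\otimes\Q_\ell\to H^2_{\et}(\cX_b,\Q_\ell(1))
\]
is injective. By Lemma \ref{spread} (3), the restriction of $v$ to $\cX_b$ is a linear combination of the classes $c_1(E_i)$. The same combination represents $v$ on all fibers over an \'etale neighborhood of $b$, because the zero locus of a section of a constructible $\Q_\ell$-sheaf is open. By the injectivity, these local sections of $\cN\otimes\Q_\ell$ glue to an element
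\[
v_\ell\in H^0(\cB,\cN\otimes\Q_\ell)=H^0(\cB,\cN)\otimes\Q_\ell .
\]
The equality holds since $\Q_\ell$ is a filtered union of free $\Z$-modules of finite rank. As $v\in H^2(Z)_0$, the section $v_\ell$ vanishes over $\cB[1/p]$. By flatness, it lies in $N_0\otimes\Q_\ell$, where $N_0$ is the kernel of $H^0(\cB,\cN)\to H^0(\cB[1/p],\cN)$.

Hence there are $\nu_1,\dots,\nu_u\in N_0$ and a power $a$ of $d$ such that $av_\ell=\sum_\alpha c_{\ell,\alpha}\nu_\alpha$ with $c_{\ell,\alpha}\in\Z_\ell$, for every $\ell\mid d$. We represent the $\nu_\alpha$ by line bundles $F_\alpha$ over an \'etale cover of $\cB$ of finite type. The class $av-\sum_\alpha c_{\ell,\alpha}c_1(F_\alpha)$ is torsion in every stalk of $R^2\pi_*\Z_\ell(1)$. The torsion of these stalks has bounded exponent by constructibility. After multiplying $a$ and all $c_{\ell,\alpha}$ by a power of $d$, we may assume that this class is zero in every stalk.

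Choose integers $n_\alpha$ congruent to $c_{\ell,\alpha}$ modulo $ad\Z_\ell$ for every $\ell\mid d$, and put $L:=\bigotimes_\alpha F_\alpha^{n_\alpha}$. Then $c_1(L)=av$ in every stalk of $R^2\pi_*\mu_{ad}$. So (1) holds for the restrictions $L_i$ of $L$ to a suitable refinement of the cover. Each $L_i$ represents $\sum_\alpha n_\alpha\nu_\alpha\in N_0$, which gives (2) and (3).
\end{proof}

\begin{proposition}\label{integraltwist}
Let $v\in H^2(Z)_0$, let $d\geq1$ be prime to $p$, and define $s$ by $\theta(s)=k^2v^{0,2}/d$. Then there exists a smooth proper algebraic space $\cY$ over $O$ with $\cY_\C^{\mathrm{an}}\simeq Z^s$. Moreover, the fibration of $Z^s$ comes from a morphism $\cY\to\cB$ which is isomorphic to $\pi$ \'etale locally on $\cB$.
\end{proposition}

\begin{proof}
Take $a$, $U_i$ and $L_i$ as in Lemma \ref{approx}. Let $\cG$ be a $\mu_{ad}$-gerbe on $\cX$ with class $av$. By (1), its restriction to $\cX_{U_i}$ is the gerbe of $ad$-th roots of $L_i$. So it carries a twisted line bundle $M_i$ with $M_i^{ad}\simeq L_i$. The products $M_{ij}:=M_i\otimes M_j^{-1}$ are ordinary line bundles, and by (2) they form a cocycle with values in $\cP^\tau$. By Lemma \ref{extension}, the automorphisms $\tau(M_{ij})$ are a descent datum on the schemes $\cX_{U_i}$. This datum is effective in the category of algebraic spaces, and we obtain $\cY\to\cB$. Since $\cY$ is isomorphic to $\cX$ \'etale locally on $\cB$, it is smooth and proper over $O$.

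It remains to identify the complex fiber. We regard $v$ as a gerbe on $Z$ banded by $\Z$. Since $v\in H^2(Z)_0$, we can trivialize it over the members of an open cover $\{B_\alpha\}$ of $\PP^n(\C)$. The differences of the trivializations form a cocycle $(y_{\alpha\beta})$ with values in $R^1\pi_*\Z$. By the functoriality of the Leray spectral sequence, its image in $H^1(\PP^n,R^1\pi_*\oo_Z)=H^2(Z,\oo_Z)$ is $v^{0,2}$. This holds up to a sign which is independent of $v$, and which we ignore since we may replace $v$ by $-v$.

The analytic gerbe $\cG_\C^{\mathrm{an}}$ is induced from $v$ by the homomorphism $\Z\to\mu_{ad}$ sending $1$ to $e^{2\pi i/d}$. So the trivializations give twisted line bundles $M'_\alpha$ on $Z_{B_\alpha}$ with trivial $ad$-th power, such that
\[
M'_\alpha\otimes M'^{-1}_\beta=\exp(2\pi i\,y_{\alpha\beta}/d).
\]
By (3), the ordinary line bundles $M_i\otimes M'^{-1}_\alpha$ are numerically trivial on all fibers. Applying $\tau$ to them and using Lemma \ref{analytic}, we see that on a common refinement the cocycle $(\tau(M_{ij}))$ is cohomologous to
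\[
\tau(M'_\alpha\otimes M'^{-1}_\beta)=\exp(k^2\theta^{-1}y_{\alpha\beta}/d).
\]
The latter cocycle defines $Z^s$.
\end{proof}

\section{Proof of the main theorem}\label{secmain}

We fix $n$, and first define $N(n)$. For each deformation type of dimension $2n$ with $b_2\geq5$, we choose a component $\fM$ and representatives of the types $(e,\Delta)$ modulo $\Mon$. By Theorem \ref{syz} (1) and Lemma \ref{types}, this is a finite list. We apply Section \ref{secfamily} to each member of the list, with a common integer $k$ and a common ring $A\subset\C$. Let $N=N(n)$ be a positive integer such that
\begin{itemize}
\item $N$ is divisible by $6k$ and by the discriminants of the lattices $\Lambda$, and
\item $A[1/N]$ is finite over a polynomial subring $\Z[1/N][x_1,\dots,x_c]$.
\end{itemize}
The second condition can be met by Noether normalization.

\begin{theorem}\label{main}
Let $p\nmid N$ be a prime, $K$ a finite extension of $\Q_p$, and $X$ a $2n$-dimensional irreducible symplectic variety over $K$ with $b_2\geq5$. Suppose that $X_{\overline K}$ has a Lagrangian fibration whose index $m$ is prime to $p$. Then the following are equivalent.
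\begin{enumerate}
\item $X$ has finite monodromy.
\item $X$ has potentially good reduction.
\item For some finite extension $K'/K$, there exist a smooth proper algebraic space $\cY$ over $\oo_{K'}$ with generic fiber $X_{K'}$ and a flat morphism $\cY\to\PP^n_{\oo_{K'}}$ which extends the fibration, for suitable coordinates on its base.
\end{enumerate}
\end{theorem}

Clearly (3) implies (2), and (2) implies (1) by smooth and proper base change for algebraic spaces. In what follows, we assume (1).

We send $x_1,\dots,x_c$ to algebraically independent elements of $\Z_p$, and extend this to an embedding of $A$ in $\overline\Q_p$. Its image lies in $\overline\Z_p$ by integrality. We extend it further to an isomorphism $\C\simeq\overline\Q_p=\overline K$, and use this isomorphism to form $X_\C$. The Beauville--Bogomolov pairing on $\NS(X_{\overline K})$, and hence $m$, does not depend on this choice (\cite[Definition-Proposition 2.2]{Tak}).

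Let $e$ be the class of the fibration. We mark $X_\C$ so that it lies in one of the chosen components $\fM$ and has one of the chosen types $(e,\Delta)$. Let $\sigma_X$ be its period, and let $y\in S(\C)=S(\overline\Q_p)$ be the image of $x:=[\sigma_X]\in D$. The following is the usual Kuga--Satake argument (cf.\ \cite[Lemma 9.3.1]{And}).

\begin{lemma}\label{integral}
The point $y$ extends to a point of $S(\overline\Z_p)$.
\end{lemma}

\begin{proof}
Let $G$ be the Kuga--Satake abelian variety attached to $y$. Its Mumford--Tate group is contained in $\GSpin(V_\Q)$. The Hodge structure $V_\Q$ defined by $x$ is a Hodge substructure of $\End H^1(G,\Q)$, on which $\GSpin(V_\Q)$ acts through $\mathrm{SO}(V_\Q)$. It is also a quotient of $H^2(X_\C,\Q(1))$.

We may replace $K$ by finite extensions. So we may assume that $G$ is defined over $K$ and, by \cite{Del82}, that the Galois group acts on $H^1_{\et}(G_{\overline K},\Q_\ell)$ through $\GSpin(V_\Q)(\Q_\ell)$. The motive $H^2(X)$ is abelian by \cite[Theorem 1.5.1]{And}. Hence the morphism $H^2(X_\C,\Q(1))\to V_\Q\subset\End H^1(G,\Q)$ is absolutely Hodge, and we may assume that its $\ell$-adic realization is Galois equivariant.

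By (1), an open subgroup of the inertia group acts trivially on $V\otimes\Q_\ell$. This subgroup acts on $H^1_{\et}(G_{\overline K},\Q_\ell)$ by scalars, and hence through a finite group by Grothendieck's monodromy theorem. By \cite{ST}, the abelian variety $G$ has potentially good reduction. Its polarization and level structure extend, so the image of $y$ lies in $\mathcal{A}(\overline\Z_p)$. Since $S\to\mathcal{A}$ is finite, the lemma follows from the valuative criterion.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
The morphism $T\to S$ is smooth and surjective, and $\overline\Z_p$ is strictly henselian. So $y$ lifts to a point $t\in T(\overline\Z_p)$. This point is defined over a ring $O$ as in Section \ref{secdvr}, and we use the notation of that section.

By Proposition \ref{family}, the variety $Z$ has a marking with $Z\in\fM$, with fibration class $e$, with period $\sigma$ satisfying $[\sigma]=x$, and with $\Delta(Z)\supset\Delta$. Since $\Phi_\sigma=\Phi_{\sigma_X}=\Delta\cup-\Delta$, we have $\Delta(Z)=\Delta$. After rescaling $\sigma_X$, we can write $\sigma_X=\sigma+\lambda(s)e$ for a unique $s$. Lemma \ref{istwist} gives $X_\C\simeq Z^s$.

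We compute $s$. Take $h\in\NS(X_\C)\subset\Lambda$ with $q(h,e)=m$. Since $q(\sigma_X,h)=0$, we have $\lambda(s)=-q(\sigma,h)/m$. By Lemma \ref{uniform} (2), there is $w\in H^2(Z)_0$ with $kh-w\in\NS(Z)$. Therefore
\[
\lambda(s)=-\frac{q(\sigma,w)}{km}.
\]
By Lemma \ref{period} and the injectivity of $\lambda$, we have $\theta(s)=k^2v^{0,2}/d$ for
\[
v=\pm q(e,H)\,w\in H^2(Z)_0,\qquad d=k^3m .
\]
As $d$ is prime to $p$, Proposition \ref{integraltwist} gives a smooth proper algebraic space $\cY$ over $O$, flat over $\PP^n_O$, with $\cY_\C^{\mathrm{an}}\simeq X_\C^{\mathrm{an}}$. This isomorphism is algebraic by GAGA. It preserves the class $e$, so it is compatible with the fibrations up to an automorphism of $\PP^n$. Since $\C=\overline\Q_p$ and all these objects are of finite presentation, they descend to a finite extension $K'$ of $K$ and its ring of integers. This proves (3). \qed

\begin{remark}
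After enlarging $N$, the special fiber of $\cY$ is again symplectic. Indeed, we may assume that $\cZ\to T$ has a nondegenerate relative $2$-form locally on $T$. Then $\cX$ has such a form $\omega$. A vertical vector field $\xi$ in characteristic $0$ satisfies $\iota_\xi\omega=\pi^*\alpha$ for a $1$-form $\alpha$ on the base (\cite[Section 2.1]{Aba}), so $\exp(\xi)^*\omega-\omega=\pi^*d\alpha$. It follows that $\tau(M_{ij})^*\omega-\omega$ is the pullback of a $2$-form $\beta_{ij}$ which is regular in characteristic $0$ and over $B^\circ$, hence everywhere. Since $H^1(\PP^n_O,\Omega^2)=0$, there are forms $\beta_i$ such that the forms $\omega+\pi^*\beta_i$ glue on $\cY$. They are nondegenerate, because $(\omega+\pi^*\beta_i)^n=\omega^n$.
\end{remark}

\section{Remarks on varieties of large Picard number}\label{seclarge}

In this section, $p\nmid N(n)$, and $X$ is a $2n$-dimensional irreducible symplectic variety with $b_2\geq5$ over a finite extension $K$ of $\Q_p$. We put $\NS:=\NS(X_{\overline K})$, and write $\rho$ for its rank.

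\begin{proposition}\label{birational}
Suppose that $\NS$ contains a primitive isotropic class $e$ with $p\nmid m(e)$. Then $X$ has finite monodromy if and only if, after a finite extension of $K$, it is birational to an irreducible symplectic variety with good reduction.
\end{proposition}

\begin{proof}
A birational map between irreducible symplectic varieties is an isomorphism in codimension one, so it induces a Galois equivariant isomorphism on $H^2$. This gives the ``if'' part.

Conversely, we identify $\overline K$ with $\C$, and mark $X_\C$. Let $\sigma$ be its period. After changing the sign of $e$, we may assume that $e$ lies in the closure of $\Pos_\sigma$. Choose $\eta\in\NS$ with $q(\eta,e)>0$ which is not orthogonal to any element of $\Phi_\sigma$. By Lemma \ref{nef} and Theorem \ref{torelli}, there is a projective birational model $X'$ of $X_\C$ with the same period, on which $e$ is nef. By Theorem \ref{syz} (2), it has a Lagrangian fibration of index $m(e)$. The variety $X'$ and the birational map are defined over a finite extension of $K$, and we apply Theorem \ref{main} to $X'$.
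\end{proof}

\begin{lemma}\label{lattice}
Suppose that $\rho\geq5$ and that $q$ has rank at least $3$ on $\NS\otimes\mathbb{F}_p$. Then $\NS$ contains a primitive isotropic class $e$ with $p\nmid m(e)$.
\end{lemma}

\begin{proof}
A nondegenerate ternary form over $\mathbb{F}_p$ is isotropic, so $\NS\otimes\mathbb{F}_p$ contains an isotropic vector outside its radical. Since $p$ is odd, this vector lifts to an isotropic vector of $\NS\otimes\Z_p$ by Hensel's lemma. By Meyer's theorem, the smooth quadric $q=0$ in $\PP(\NS_\Q)$ has a rational point, so it satisfies weak approximation. Hence there is a primitive isotropic class $e\in\NS$ whose reduction modulo $p$ is not in the radical. This means that $p\nmid m(e)$.
\end{proof}

\subsection*{Proof of Theorem \ref{intro2}}
In the first case, Lemma \ref{lattice} applies directly. Suppose that $2\rho\geq b_2+3$. Since $\rho\leq b_2-2$, we have $\rho\geq5$. The form on $\Lambda\otimes\mathbb{F}_p$ is nondegenerate by the choice of $N$, and $\NS$ is primitive in $\Lambda$. So the radical of $\NS\otimes\mathbb{F}_p$ has dimension at most $b_2-\rho$, and the rank of $q$ on $\NS\otimes\mathbb{F}_p$ is at least $2\rho-b_2\geq3$. In both cases, the equivalence follows from Lemma \ref{lattice} and Proposition \ref{birational}.

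Finally, suppose that $\rho=b_2-2$ and $b_2\geq7$. Then $2\rho\geq b_2+3$. An open subgroup of the inertia group acts trivially on $\NS$, and by unipotent isometries on the orthogonal complement of $\NS$ in $H^2_{\et}(X_{\overline K},\Q_\ell(1))$. This complement is a nondegenerate plane, whose orthogonal group has no nontrivial unipotent element. Thus $X$ has finite monodromy, and the last assertion follows. \qed

\end{document}
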